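\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\D}{{\rm d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\curl}{\mathop{\mathrm{curl}}}
\newcommand{\lin}{{\rm lin}}

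\begin{document}

\title{Spiral relaxation of viscous vortices\\ and Kolmogorov's $-5/3$ spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a rigorous version of Lundgren's derivation of the Kolmogorov
spectrum from the dynamics of a stretched vortex. For a large class of
monotone vortices, and for small perturbations of arbitrary shape, we
determine the time-averaged energy spectrum of the exact Navier-Stokes
solution, and we obtain the law $k^{-5/3}e^{-2\nu k^2/3a}$ with an explicit
prefactor. For spiral initial data the law holds in the whole range
$Re^{1/4} \ll k \lesssim Re^{1/2}$. It is also realized, over any prescribed
number of decades, by smooth solutions of the unforced equations on the
three-dimensional torus. The main step is an asymptotic formula describing
how a planar vortex relaxes to axisymmetry on the time scale $Re^{1/3}$. It
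is proved using a relative entropy adapted to the level lines of the spiral.
\end{abstract}

\section{Introduction}\label{sec1}

A vortex does not rotate rigidly, and any disturbance it carries is wound
into a spiral that gets tighter and tighter. Viscosity erases this spiral
after a number of turnover times of order $Re^{1/3}$, where $Re$ is the
Reynolds number \cite{Lu,RY,BL}. In 1982, Lundgren \cite{Lu} discovered that
the same process has a remarkable signature when it takes place in a vortex
tube that is stretched along its axis at a constant rate $a$. Averaged over
the life of the tube, the energy spectrum is proportional to
\[
  k^{-5/3}\,\exp\Bigl(-\frac{2\nu k^2}{3a}\Bigr)\,,
\]
whatever the profile of the vortex and the shape of the disturbance. Thus
Kolmogorov's exponent comes out of a calculation based on the equations of
motion, rather than on dimensional analysis. The model has been used ever
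since to describe the fine structure of turbulence \cite{Gi,PS,ZSXY}. The
calculation, however, is formal. It replaces the solution by an ansatz in
which the spiral is passively advected, and to our knowledge its conclusion
has not been established for solutions of the Navier-Stokes equations.

The obstacle lies in the two-dimensional dynamics. Using the resolvent bounds
of Li, Wei, and Zhang \cite{LWZ}, Gallay \cite{Ga} proved that the Lamb-Oseen
vortex returns to axisymmetry in a time of order $Re^{2/3}$ after a
perturbation of relative size $Re^{-5/6}$, both up to logarithms. He also
pointed out the gap between that result and the physical time scale
$Re^{1/3}$. In the inviscid case, the formation of the spiral is understood
for the linearized equation \cite{BCV,IJ2}, and for Gevrey perturbations of a
point vortex \cite{IJ1}. Upper bounds on the decay are not sufficient to
compute a spectrum: one has to identify the spiral itself, in a strong norm,
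up to the time when it is dissipated. This is what we do in the present
paper, and Lundgren's law follows.

\medskip
We start from the planar vorticity equation in dimensionless form,
\begin{equation}\label{omeq}
  \partial_t\omega + u\cdot\nabla\omega \,=\, \nu\Delta\omega\,,\qquad
  u \,=\, u[\omega] \,:=\, \frac{1}{2\pi}\,\frac{x^\perp}{|x|^2}*\omega\,,
\end{equation}
where $\nu = Re^{-1}\ge 0$. For initial data in $L^1\cap L^\infty$ there is a
unique global solution (Yudovich's solution if $\nu = 0$). We use polar
coordinates $(r,\theta)$ and the variable $y = r^2/2$, so that
$\D x = \D y\dd\theta$. Primes denote derivatives with respect to $y$, and
$f = \sum_n f_n(r)e^{in\theta}$ is the Fourier expansion of a function $f$.

\begin{hyp}\label{hyp}
The unperturbed vortex is $\bar\omega(x) = W(y)$, where
$W \in C^\infty([0,\infty))$ is positive and $\int_0^\infty yW\dd y < \infty$.
The function $q = -W'$ satisfies $q > 0$ and $|q'| \le bq$ for some $b > 0$.
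\end{hyp}

Examples are the Lamb-Oseen vortex $W = e^{-y/2}/(4\pi)$, the algebraic
vortices $W = (1+y)^{-p}$ with $p > 2$, and all smooth profiles with $W' < 0$
that coincide with one of these for large $y$. The velocity of the vortex is
$\Omega\,x^\perp$, where $\Omega(y) = \frac{1}{2y}\int_0^y W$. The linearized
Euler equation reads $\partial_t f + \Lambda f = 0$, where
\begin{equation}\label{Lamdef}
  \Lambda f \,=\, \Omega\,\partial_\theta f - q\,x\cdot u[f]\,,
\end{equation}
and we study it in the space $X = L^2(\R^2,q^{-1}\D x)$. Note that $X$ is
embedded in $L^1\cap L^2$. We denote
$\|\cdot\|_{1,2} = \|\cdot\|_{L^1} + \|\cdot\|_{L^2}$. The following result
is essentially known, see \cite{BCV} for a more precise statement under
slightly different assumptions. We include a short proof.

\begin{prop}\label{prop:scat}
The operator $\Lambda$ generates a unitary group in $X$. If $f \in X$ and
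$\int xf\dd x = 0$, the limit
\[
  f^+ \,=\, \lim_{t\to+\infty} e^{t\Omega\partial_\theta}\,e^{-t\Lambda}f
\]
exists in $X$, and $\|f^+_n\|_X = \|f_n\|_X$ for all $n$.
\end{prop}

At time $t$, the $n$-th mode of the spiral has radial wavenumber $\beta_n t$,
where $\beta_n(r) = |n\,\partial_r\Omega|$. The effect of viscosity is
therefore expected to be described by the operator
\begin{equation}\label{Ddef}
  D_\nu(t) f \,=\, \sum_n e^{-\nu\beta_n(r)^2t^3/3}f_n(r)\,e^{in\theta}\,.
\end{equation}
Our first theorem confirms this for the nonlinear equation.

\begin{thm}\label{thm:2D}
Assume that $f$ is measurable, $|f| \le q$, and $\int xf\dd x = 0$. For any
$\eta > 0$ there exists $\kappa > 0$ such that the solution of \eqref{omeq}
with initial data $\bar\omega + \epsilon f$, $\epsilon > 0$, satisfies
\begin{equation}\label{law}
  \bigl\|\omega(t) - e^{\nu t\Delta}(\bar\omega + \epsilon f_0)
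  - \epsilon D_\nu(t)\,e^{-t\Lambda}(f-f_0)\bigr\|_{1,2} \,\le\, \eta\,\epsilon
\end{equation}
i) for $0 \le t \le T$, if $T \ge 1$, $\nu \ge 0$, and
$\epsilon T + \nu T^2 \le \kappa$;\\[1mm]
ii) for all $t \ge 0$, if $0 < \nu \le \kappa$ and
$\epsilon \le \kappa\nu^{1/3}$.\\[1mm]
The constant $\kappa$ is uniform when $f$ varies in a compact subset of
$L^1(\R^2)$.
\end{thm}

We now turn to three dimensions. Fix $a > 0$. If $\omega$ solves \eqref{omeq},
then
\begin{equation}\label{lund}
  \Bigl(-\frac a2\,x + \sqrt S\,u(\sqrt S x,t)\,,\ ax_3\Bigr)\,,\qquad
  \hbox{where}\quad S \,=\, e^{at'} \,=\, 1 + at\,,
\end{equation}
is an exact solution of the Navier-Stokes equations in $\R^3$, with time
variable $t'$ and viscosity $\nu$ \cite{Lu}. It represents a vortex tube with
axial vorticity $\omega_3 = S\omega(\sqrt Sx,t)$, whose material length grows
like $S$. The tube is followed until $t = T$, that is, for
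$0 \le t' \le t_* = a^{-1}\log(1+aT)$. The time-integrated energy spectrum of
a portion of unit initial length is
\[
  E(k) \,=\, \int_0^{t_*}\frac{S}{8\pi^2k^2}\int_{|\xi|=k}
  |\hat\omega_3(\xi,t')|^2\dd\sigma(\xi)\dd t'\,.
\]
We average it over shells, using an arbitrary real and nonzero function
$\chi \in C_c^\infty((\frac12,2))$:
\begin{equation}\label{Zdef}
  Z(k) \,=\, 2\int_0^\infty\chi(k'/k)^2\,k'^2E(k')\dd k'
  \,=\, \int_0^T S\,\bigl\|\chi(\sqrt S\,|D|/k)\,\omega(t)\bigr\|_{L^2}^2\dd t\,.
\end{equation}
Here $D = -i\nabla$. Given a profile $F \in X$, Lundgren's prediction is
\begin{equation}\label{EL}
  E_F(k) \,=\, \frac{\epsilon^2a^{1/3}}{3}\,\cA_F\Bigl(\frac{k}{k_T}\Bigr)\,
  k^{-5/3}\,e^{-2\nu k^2/(3a)}\,,\qquad
  \cA_F(\lambda) \,=\, \sum_{n\neq0}\int_{\{\beta_n>\lambda\}}
  \frac{|F_n|^2}{\beta_n^{4/3}}\dd x\,,
\end{equation}
where $k_T = a^{1/2}T^{3/2}$. The factor $\cA_F(k/k_T)$ accounts for the
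finite lifetime of the tube, and it converges to the constant $\cA_F(0)$ as
$k/k_T \to 0$. We denote by $Z_F(k)$ the shell average \eqref{Zdef} of $E_F$.

Finally, let $\cT$ be the set of real functions with finitely many Fourier
modes, all of which belong to $C_c^\infty((0,\infty))$. The {\em spiral}
with profile $F \in \cT$ is
\begin{equation}\label{hdef}
  h(t) \,=\, \sum_n F_n(r)\,e^{in(\theta-\Omega t)}\,e^{-\nu\beta_n^2t^3/3}\,.
\end{equation}
Our main result is the following.

\begin{thm}\label{thm:main}
Assume in addition that $\bar\omega \in H^N(\R^2)$ for all $N$. Fix
$K, p > 0$, and suppose that $\epsilon \ge T^{-p}$ and $0 \le \nu T^3 \le K$.
\\[1mm]
a) Let $\omega(0) = \bar\omega + \epsilon f$, where $f$ is as in
Theorem~\ref{thm:2D} and is not radial. Then $0 < \cA_{f^+}(0) < \infty$, and
\begin{equation}\label{mainA}
  Z(k) \,=\, Z_{f^+}(k) + o\bigl(\epsilon^2k^{4/3}\bigr)\qquad
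  \hbox{as } T\to\infty \hbox{ and } \epsilon T\to0\,,
\end{equation}
uniformly for $k/k_T$ in compact subsets of $(0,\infty)$.\\[1mm]
b) Let $F \in \cT\setminus\{0\}$ satisfy $F_0 = 0$, and let
$\omega(0) = \bar\omega + \epsilon h(T^{1/2})$. There exist $\kappa, C > 0$,
independent of $\epsilon,\nu,T$, such that, if $T \ge C$ and
$\epsilon T \le \kappa$, then
\begin{equation}\label{mainB}
  |Z(k) - Z_F(k)| \,\le\, C\epsilon^2k^{4/3}\Bigl(\frac{T^{3/4}}{k}\Bigr)^{2/3}
  \qquad\hbox{for } T^{3/4} \le k \le k_T\,.
\end{equation}
\end{thm}

In both cases the main term is of size $\epsilon^2k^{4/3}$ when $k/k_T$ is
small. If $\nu T^3 = K$, part b) provides an inertial range
$Re^{1/4} \ll k \ll Re^{1/2}$, followed by a dissipation range with Gaussian
cutoff.

The solutions \eqref{lund} have infinite energy, since the strain is imposed
at infinity. This can be avoided. For a solution $\mathbf u$ on the torus
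$\T^3 = (\R/2\pi\mathbb{Z})^3$, the shell average of the time-integrated
energy spectrum is simply
\[
  Z_{\mathbf u}(k) \,=\, \int_0^{t_*}\bigl\|\chi(|D|/k)\curl\mathbf u(t')
  \bigr\|_{L^2(\T^3)}^2\dd t'\,.
\]

\begin{thm}\label{thm:torus}
Given $N \ge 1$ and $\eta > 0$, there exist $\nu_*, t_*, c > 0$ and a smooth
solution $\mathbf u$ of the unforced Navier-Stokes equations on
$\T^3\times[0,t_*]$, with viscosity $\nu_*$, such that
\[
  1-\eta \,\le\, \frac{Z_{\mathbf u}(k)}{c\int_0^\infty\chi(k'/k)^2\,k'^2\,
  k'^{-5/3}\,e^{-2k'^2/(3k_d^2)}\dd k'} \,\le\, 1+\eta
  \qquad\hbox{for } \frac{k_d}{N} \le k \le Nk_d\,,
\]
where $k_d = (a/\nu_*)^{1/2}$. The initial velocity is the sum of a fixed ABC
flow and of a slender vortex tube. The cross section of the tube approximates
a rescaled copy of the data in Theorem~\ref{thm:main}~b), for any prescribed
profiles $W$ and $F$.
\end{thm}

\begin{rems}\quad\\[1mm]
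{\bf 1.} The data are not tuned to produce the exponent $-5/3$. They only
affect the prefactor in \eqref{EL}, and the small scales are created by the
evolution. In part a) the shape $f$ is fixed and need not even be continuous.
In part b) the initial spiral has wavenumbers of order $T^{1/2}$, far below
the range considered in \eqref{mainB}.\\[1mm]
{\bf 2.} For the Lamb-Oseen vortex, Theorem~\ref{thm:2D} reaches perturbations
of relative size $o(Re^{-1/3})$ and shows that the relaxation time is exactly
of order $Re^{1/3}$. Indeed, if $\nu\to0$ and $\epsilon\nu^{-1/3}\to0$, then
for any $s > 0$
\[
  \epsilon^{-2}\sum_{n\neq0}\|\omega_n(s\nu^{-1/3})\|_{L^2}^2
  \,\longrightarrow\, \sum_{n\neq0}\int_{\R^2}|f_n^+|^2\,
  e^{-2\beta_n^2s^3/3}\dd x\,.
\]
The theorem does not contain the result of \cite{Ga}, which holds uniformly in
a ball of $X$ and gives exponential decay. We only show that the remainder in
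\eqref{law} stays small.\\[1mm]
{\bf 3.} Our results fall short of Lundgren's picture in one respect: his
spirals have amplitude of order one, whereas we need $\epsilon T$ to be small.
If $\epsilon$ is small but independent of $Re$, part b) gives an inertial
range whose end points have ratio of order $\epsilon^{-3/4}$, uniformly as
$\nu\to0$. The dissipation range is reached only if
$\epsilon \lesssim Re^{-1/3}$. We make no claim about statistically steady
turbulence, and the prefactor in \eqref{EL} is not related to an anomalous
dissipation rate.
\end{rems}

The amplitude $Re^{-1/3}$ is familiar from the stability theory of the Couette
and Kolmogorov flows in Sobolev spaces \cite{MZ,CJWZ}, where it is reached by
a detailed study of resonances. In our approach it has a geometric meaning. As
long as $\epsilon t$ is small, the level lines of the vorticity
$\bar\omega + \epsilon h(t)$ do not overturn, and they can serve as a
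reference in a relative entropy estimate. The dangerous term in the usual
energy estimate, which contains $\partial_r h \sim t$, then disappears. The
idea of using a convex function of the vorticity that depends on the
streamwise variable is due to Brenier \cite{Br}, who introduced it for the
hydrostatic Euler equations, see also \cite{Gr}. For a radial reference our
functional is the classical combination of the angular momentum and a Casimir
invariant \cite{MP,Dr}, and for a Gaussian reference it is the relative
entropy used in \cite{GW}.

The paper is organized as follows. Section~\ref{sec2} contains the linear
theory. The relative entropy estimate is proved in Section~\ref{sec3}, and
applied to Theorem~\ref{thm:2D} in Section~\ref{sec4}. The energy spectrum is
computed in Section~\ref{sec5}, and Section~\ref{sec6} is devoted to
Theorem~\ref{thm:torus}.

\section{The linearized operator and its spiral solutions}\label{sec2}

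\subsection{Diffusion of the unperturbed vortex}

Let $W^\tau$, $q^\tau$, $\Omega^\tau$ be the profiles associated with the
vortex $e^{\tau\Delta}\bar\omega$. Since
$\Omega' = -\frac{1}{2y^2}\int_0^y zq(z)\dd z$, we have
\begin{equation}\label{Omest}
  -\Omega'(y) \,\asymp\, (1+y)^{-2}\,,\qquad
  \Omega(0) - \Omega(y) \,\asymp\, \frac{y}{1+y}\,,\qquad
  \partial_\tau\Omega^\tau \,=\, -q^\tau\,.
\end{equation}

\begin{lem}\label{lem:heat}
For all $\tau \ge 0$ we have $0 < q^\tau \le \|q\|_{L^\infty}$. If
$\tau \le \tau_0 := 1/(4b)$, then $|(q^\tau)'| \le 2bq^\tau$ and
$q^\tau \le 2bW^\tau$.
\end{lem}

\begin{proof}
Integrating $|q'| \le bq$ over $(y,\infty)$ gives $q \le bW$, so $q$ and $q'$
are bounded. On radial functions in $\R^d$ the Laplacian is
$\Delta_d = 2y\partial_y^2 + d\,\partial_y$, and
$\partial_y\Delta_d = \Delta_{d+2}\partial_y$. Hence $q^\tau$ and $(q^\tau)'$
are the bounded solutions of the heat equation in dimensions $4$ and $6$ with
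data $q$ and $q'$. This proves the first claim. If $B = b/(1-2b\tau)$, the
functions $z_\pm = Bq^\tau \pm (q^\tau)'$ satisfy
\[
  \partial_\tau z_\pm \,=\, \Delta_6z_\pm \mp 2Bz_\pm + (2B^2 \pm 2B^2)q^\tau\,,
\]
so they remain nonnegative. The last claim follows by integration in $y$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:scat}}

The operator $\Lambda$ vanishes on radial functions. On the mode $n\neq0$ it
acts as $inH_n$, where
\begin{equation}\label{Bndef}
  H_n \,=\, \Omega - qB_n\,,\qquad (B_nf)(r) \,=\, \frac{1}{2|n|}\int_0^\infty
  \min\Bigl(\frac{r}{r'},\frac{r'}{r}\Bigr)^{|n|}f(r')\,r'\dd r'\,.
\end{equation}
Here $B_n$ is the inverse of $-\partial_r^2 - r^{-1}\partial_r + n^2r^{-2}$.
The operator $qB_n$ on $L^2(q^{-1}\D y)$ is unitarily equivalent to the
operator $V = q^{1/2}B_nq^{1/2}$ on $L^2(\D y)$, which is nonnegative and has
a continuous kernel. It is of trace class, because
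$\int V(y,y)\dd y = W(0)/(2|n|)$. Thus $H_n$ is bounded and selfadjoint, with
essential spectrum $[0,\Omega(0)]$, and $e^{-t\Lambda}$ is unitary.

By the Kato-Rosenblum theorem \cite[Section~X.4]{Ka}, the strong limit of
$e^{int\Omega}e^{-intH_n}$ as $t\to+\infty$ exists on the absolutely
continuous subspace of $H_n$. It is an isometry that intertwines $H_n$ and
$\Omega$. The condition $\int xf\dd x = 0$ means that $f_{\pm1}$ is orthogonal
to $rq$. So it suffices to show that the singular subspace of $H_n$ is spanned
by $rq$ if $|n| = 1$, and is trivial otherwise. The sum over $n$ is then
handled by dominated convergence.

\smallskip\noindent{\bf Eigenvalues.} Since $H_n \le \Omega$, there is no
eigenvalue $c \ge \Omega(0)$. A direct calculation gives $B_1(rq) = r\Omega$.
Schur's test with the function $rq$ then shows that
$|n|\int\bar fB_nf\dd y \le \int\Omega|f|^2q^{-1}\D y$, with equality only if
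$|n| = 1$ and $f$ is a multiple of $rq$ (or $f = 0$). This settles the case
$c \le 0$.

Assume now that $H_nf = cf$, where $c$ is the value of $\Omega$ at some radius
$r_c > 0$. The function $\phi = B_nf$ is of class $C^1$, vanishes at infinity,
and satisfies
\[
  -\partial_r^2\phi - \frac1r\partial_r\phi + \frac{n^2}{r^2}\phi
  \,=\, f \,=\, \frac{q\,\phi}{\Omega-c}\,.
\]
As $f \in L^2_{\rm loc}$, we must have $\phi(r_c) = 0$. On $(r_c,\infty)$ we
have $\Omega < c$, and the maximum principle gives $\phi = 0$ there. Thus
$\partial_r\phi(r_c) = 0$. For $r < r_c$ close to $r_c$, the equation implies
$|\partial_r^2\phi(r)| \le C\sup_{[r,r_c]}|\partial_r\phi|$. Hence $\phi$
vanishes near $r_c$, and then everywhere.

\smallskip\noindent{\bf Singular continuous spectrum.} We use Mourre's theorem
\cite{Mo,ABG} in the following form; see \cite{GNRS} for its application to
shear flows. Let $H$ be bounded and selfadjoint, and let $U_\lambda$ be a
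unitary group such that $\lambda\mapsto U_\lambda HU_\lambda^{-1}$ is $C^2$ in
norm, with derivative $\dot H$ at $\lambda = 0$. If $J$ is an open interval
and $\one_J(H)(\dot H - 1)\one_J(H)$ is compact, then $H$ has no singular
continuous spectrum in $J$.

Take $H = \Omega - V$ and $J \Subset (0,\Omega(0))$. Choose
$v \in C_c^\infty((0,\infty))$ such that $v\Omega' = 1$ near
$\Omega^{-1}(\bar J)$, and let $U_\lambda$ be the unitary group induced on
$L^2(\D y)$ by the flow of $v\partial_y$. The kernel of $V$ has the form
$\phi_1(y_<)\phi_2(y_>)$, where $y_<$ and $y_>$ are the smaller and the larger
of its two arguments. The flow preserves the order, so the kernel of
$U_\lambda VU_\lambda^{-1}$ is $(U_\lambda\phi_1)(y_<)(U_\lambda\phi_2)(y_>)$.
It depends smoothly on $\lambda$ in the Hilbert-Schmidt norm. Therefore
$\dot H - v\Omega'$ is compact. Since $\psi(H) - \psi(\Omega)$ is compact for
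any continuous $\psi$, the hypothesis of the theorem is satisfied. \qed

\begin{lem}\label{lem:Afinite}
If $f$ is as in Theorem~\ref{thm:main}~a), then $0 < \cA_{f^+}(0) < \infty$.
\end{lem}

\begin{proof}
Positivity follows from Proposition~\ref{prop:scat}. As $W$ is decreasing and
$yW$ is integrable, we have $q \le bW \le C(1+y)^{-2}$. In view of
\eqref{Omest}, this gives
$\beta_n^{-4/3} \le C(\Omega(0)-\Omega)^{-2/3}q^{-1}$. Now
$\Omega(0) - H_n \ge \Omega(0) - \Omega$, and the function $z\mapsto z^{-2/3}$
is operator decreasing. Using the intertwining property, we obtain
\[
  \cA_{f^+}(0) \,\le\, C\sum_{n\neq0}\bigl\langle(\Omega(0)-H_n)^{-2/3}f_n,f_n
  \bigr\rangle_X \,\le\, C\int_{\R^2}\frac{|f|^2}{(\Omega(0)-\Omega)^{2/3}}\,
  \frac{\D x}{q}\,.
\]
The last integral is finite because $|f| \le q$.
\end{proof}

\subsection{Estimates for spirals}

\begin{lem}\label{lem:spiral}
Let $F \in \cT$ and let $h$ be given by \eqref{hdef}. For $0 \le \nu \le 1$,
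$t \ge 0$, and $i+j \le 2$, we have, uniformly on $\R^2$,
\begin{gather}\label{h1}
  |\partial_th| \le C\,,\qquad |\partial_\theta^i\partial_y^jh| \le C(1+t)^j\,,
  \qquad |\partial_th + \Omega\partial_\theta h - \nu\Delta h| \le C\nu(1+t)\,,\\
  \label{h2}
  |x\cdot u[h]| \le \frac{C}{(1+t)^2}\,,\qquad
  |\nabla(x\cdot u[h])| + |u[h-F_0]| \le \frac{C}{1+t}\,,
\end{gather}
where $C$ depends only on $W$ and $F$.
\end{lem}

\begin{proof}
If $n\neq0$, the function $\beta_n$ is bounded from below on the support of
$F_n$. So the factor $e^{-\nu\beta_n^2t^3/3}$, its radial derivatives of any
given order, and its time derivative are bounded uniformly in $\nu$ and $t$.
This gives the first two bounds. The third one follows because the Laplacian
of the $n$-th term of $h$ equals $-\beta_n^2t^2$ times that term, up to an
error $\cO(1+t)$.

The $n$-th mode of the stream function is $-B_nh_n$, and that of $x\cdot u[h]$
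is $inB_nh_n$. We split the integral \eqref{Bndef} at $r' = r$, and integrate
by parts in both pieces using the phase $e^{-in\Omega t}$. One integration
shows that $\partial_rB_nh_n$ and $r^{-1}B_nh_n$ are $\cO(t^{-1})$. In
$B_nh_n$ itself the boundary terms at $r' = r$ cancel, and a second
integration gives $\cO(t^{-2})$.
\end{proof}

\section{Relative entropy estimates}\label{sec3}

Fix an annulus $\cU = \{y_1 \le y \le y_2\}$ with $y_1 > 0$, and a number
$M \ge 1$. In this section, constants denoted by $C$ depend only on $W$,
whereas $C_*$ and $\kappa_*$ may also depend on $\cU$ and $M$. Given
$T \ge 1$, we say that a smooth function $g$ on $\R^2\times[0,T]$ is
{\em admissible} if it is supported in $\cU$ and
\begin{equation}\label{adm}
  |\partial_tg| \le M\,,\qquad |\partial_\theta^i\partial_y^jg| \le MT^j
  \quad\hbox{for } i+j \le 2\,.
\end{equation}
We assume throughout that $\epsilon T + \nu T^2 \le \kappa_*$, where
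$\kappa_*$ is small enough. Let $\omega$ be the solution of \eqref{omeq} with
initial data $\bar\omega + \epsilon f$, where $|f| \le Mq$. Then
$0 \le \omega \le 2W(0)$, and $\omega$ has a finite second moment. We compare
$\omega$ with
\[
  \omega_a \,=\, W^\tau + \epsilon g\,,\qquad\hbox{where } \tau = \nu t\,,
\]
and we write $\tilde\omega = \omega - \omega_a$, $u_a = u[\omega_a]$, and
$u_g = u[g]$.

\subsection{A distance based on level sets}

We extend $W^\tau$ to $y < 0$ as the affine function $W^\tau(0) - q^\tau(0)y$.
By \eqref{adm} we have
$\frac12q^\tau \le -\partial_y\omega_a \le 2q^\tau$. So, for any level
$s > 0$, there are unique real numbers $\bar\rho(\tau,s)$ and
$\rho(t,s,\theta)$ such that
\[
  W^\tau(\bar\rho) \,=\, s\,,\qquad \omega_a(\rho,\theta,t) \,=\, s\,.
\]
Let $\sigma(x,s,t) = \one_{\{\omega>s\}} - \one_{\{\omega_a>s\}}$. Since
$\omega_a > s$ if and only if $y < \rho$, we have $(y-\rho)\sigma \ge 0$. We
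define
\begin{equation}\label{Ddist}
  \cD(t) \,=\, \iint|y-\rho|\,|\sigma|\dd s\dd x
  \,=\, \int_{\R^2}\int_{\omega_a}^{\omega}(y-\rho)\dd s\dd x\,.
\end{equation}
This quantity is bounded on $[0,T]$, because for any $w \ge 0$
\begin{equation}\label{finite}
  \int_0^w\bar\rho_+\dd s \,\le\, yw + \int_y^\infty W^\tau(z)\dd z\,.
\end{equation}
Set $d(s,\theta) = \int_0^\infty|\sigma|\dd y$. On a set of measure $d$, the
integral of $|y-\rho|$ is at least $d^2/4$. Moreover, only a bounded range of
levels is involved, and $|\rho_s| \ge 1/C$. Therefore
\begin{equation}\label{coerc}
  \iint d^2\dd s\dd\theta \,\le\, 4\cD\,,\qquad
  \|\tilde\omega\|_{L^1} = \iint d\dd s\dd\theta \,\le\, C\cD^{1/2}\,,\qquad
  \|\tilde\omega\|_{L^2} \,\le\, C\cD^{1/2}\,.
\end{equation}
At time $t = 0$ we have $|\tilde\omega| \le C_*\epsilon q$, and $q$ varies at
most by a factor $e^b$ on intervals of length one. Thus
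$|\rho_s| \le 2e^b/q(y)$ for all $s$ between $\omega_a$ and $\omega$, so that
\begin{equation}\label{Dinit}
  \cD(0) \,\le\, C\epsilon^2\|f-g(0)\|_X^2\,.
\end{equation}

The following stability estimate is the basis of the whole paper. We denote
\[
  m_\cU^2 \,=\, \sup_{\tau\le\tau_0}\int_{\R^2\setminus\cU}q^\tau\dd x
  \,\le\, C\bigl(y_1 + y_2^{-1}\bigr)\,.
\]

\begin{prop}\label{prop:stab}
Under the assumptions above,
$\|\tilde\omega(t)\|_{1,2} + \cD(t)^{1/2} \le C\epsilon\cN$ for all
$t \in [0,T]$, where
\begin{align*}
  \cN \,=\ &\|f-g(0)\|_X + \int_0^T\Bigl(\|\partial_tg + \Lambda g
  - \nu\Delta g\|_X + m_\cU\|x\cdot u_g\|_{L^\infty}\Bigr)\dd t\\
  &+ C_*\nu T^2 + C_*\epsilon\int_0^T\|u_g\cdot\nabla g\|_{L^\infty}\dd t
  + \epsilon\Bigl(\int_0^T\|\nabla(x\cdot u_g)\|_{L^\infty}\dd t\Bigr)^2\,.
\end{align*}
\end{prop}

\subsection{The entropy inequality}

The function $\rho$ depends on $\theta$, so it is singular at $x = 0$. We
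remove this singularity by a cutoff. The difference $\zeta = \rho - \bar\rho$
vanishes unless both $\rho$ and $\bar\rho$ belong to $[y_1,y_2]$. For such
levels, implicit differentiation and the bound $\epsilon T \le 1$ give
\begin{equation}\label{zetaest}
\begin{gathered}
  |\zeta| + |\zeta_\theta| + |\zeta_{\theta\theta}| \le C_*\epsilon\,,\qquad
  |\zeta_t| \le C_*(\epsilon+\nu)\,,\qquad
  C_*^{-1} \le -\rho_s\,,\ -\bar\rho_s \le C_*\,,\\
  |\rho_{s\theta}| + |\bar\rho_{ss}| \le C_*\,,\qquad
  |\rho_{ss}| \le C_*(1+\epsilon T^2)\,.
\end{gathered}
\end{equation}
Take $\varphi \in C_c^\infty((0,\infty))$ such that $0 \le \varphi \le 1$ and
$\varphi = 1$ on $[y_1/2,2y_2]$. We define
\[
  P(t,x,s) \,=\, y - \bar\rho(\tau,s) - \varphi(y)\,\zeta(t,s,\theta)\,,\qquad
  \cE(t) \,=\, \iint\sigma P\dd s\dd x\,.
\]
Then $P_s > 0$ and $P(t,x,\omega_a) = 0$. We have $P = y-\rho$, except at
points where $|y-\rho| \ge y_1/2$, and the difference is always
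$\cO(\epsilon)$. Hence $\frac12\cD \le \cE \le 2\cD$. In what follows,
$\partial_tP$, $\nabla P$, and $\Delta P$ are computed at fixed $s$. Given a
vector field $v$, we set
\begin{equation}\label{Qdef}
  Q[v] \,=\, \partial_tP + v\cdot\nabla P + \nu\Bigl(\partial_s
  \frac{|\nabla P|^2}{P_s} - \Delta P\Bigr)\,.
\end{equation}

We first evaluate this expression when $\zeta = 0$. In that case
$1/P_s = \gamma := q^\tau(\bar\rho)$. The function $\gamma$ is Lipschitz in
$s$, with $|\gamma_s| \le 2b$ and $\gamma(0^+) = 0$ by Lemma~\ref{lem:heat}.
The heat equation gives $\bar\rho_\tau = 2\bar\rho\gamma_s - 2$ if
$\bar\rho > 0$. If $\bar\rho < 0$, then $\gamma_s = 0$ and
$\bar\rho_\tau = -2 - \bar\rho\,\partial_\tau\log q^\tau(0)$. Since
$|\nabla y|^2 = 2y$ and $\Delta y = 2$, we find
\begin{equation}\label{Qrad}
  Q[v] - x\cdot v \,=\, \begin{cases} 2\nu\gamma_s\,(y-\bar\rho)
  & \hbox{if } \bar\rho > 0\,,\\
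  \nu\bar\rho\,\partial_\tau\log q^\tau(0) & \hbox{if } \bar\rho < 0\,.
  \end{cases}
\end{equation}

\begin{lem}\label{lem:entropy}
For $0 \le t \le T$ we have
$\displaystyle \cE(t) \le \cE(0) + \int_0^t\!\iint\sigma\,Q[u]\dd s\dd x\dd t$.
\end{lem}

\begin{proof}
For small $\delta > 0$, let $P^\delta(t,x,s) = P(t,x,\max(s,\delta))$. This is
the sum of $y$ and of a function that is bounded and Lipschitz on the relevant
range of levels. For $w \in \{\omega,\omega_a\}$ we set
\[
  \cF^\delta[w] \,=\, \int_{\R^2}\int_0^wP^\delta\dd s\dd x\,,\qquad
  \cS[w] \,=\, \partial_tw + u\cdot\nabla w - \nu\Delta w\,,
\]
where $u = u[\omega]$ in both cases. Integrating by parts, we obtain
\[
  \frac{\D}{\D t}\cF^\delta[w] \,=\, \int_{\R^2}\int_0^w\bigl(\partial_t
  + u\cdot\nabla + \nu\Delta\bigr)P^\delta\dd s\dd x
  - \nu\int_{\{w>\delta\}}P_s|\nabla w|^2\dd x
  + \int_{\R^2}P^\delta\cS[w]\dd x\,,
\]
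where $s = w(x)$ in the last two integrals. (If $\nu = 0$ and $w = \omega$,
this follows from the Lagrangian representation of $\omega$.) We now use the
inequality
\[
  -P_s|\nabla w|^2 \,\le\, 2\nabla P\cdot\nabla w + \frac{|\nabla P|^2}{P_s}\,,
\]
which is an equality for $w = \omega_a$ because $P(t,x,\omega_a) = 0$. By the
divergence theorem,
\[
  \int_{\{w>\delta\}}\nabla P\cdot\nabla w\dd x \,=\,
  -\int_{\{w>\delta\}}\int_\delta^w\Delta P\dd s\dd x\,.
\]
Also, $|\nabla P|^2/P_s$ vanishes as $s\to0$, so it is the integral of its
$s$-derivative over $(0,w)$.

We integrate in time and let $\delta\to0$. All integrands are bounded by
$C_*(1+T)(1 + y + |\bar\rho|)$, so dominated convergence applies in view of
\eqref{finite}. The last term vanishes for $w = \omega$. For $w = \omega_a$ it
is supported in $\{\omega_a < \delta\}$, where $0 \le P^\delta \le y$ and
$|\cS[\omega_a]| \le C|x|q^\tau$, so it tends to zero. Thus the increment of
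$\int\!\int_0^wP$ is at most the time integral of $\int\!\int_0^wQ[u]$, with
equality for $w = \omega_a$. The lemma follows by subtraction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:stab}}

We write $Q[u] = Q[u_a] + \tilde u\cdot\nabla P$, where
$\tilde u = u[\tilde\omega]$. The symmetry of the Biot-Savart kernel gives
$\int\tilde\omega\,x\cdot\tilde u\dd x = 0$, which expresses the conservation
of angular momentum. By \eqref{zetaest} we have
$|\nabla(\varphi\zeta)| \le C_*\epsilon$, with no loss in $T$. Hence
\begin{equation}\label{est1}
  \Bigl|\iint\sigma\,\tilde u\cdot\nabla P\dd s\dd x\Bigr| \,\le\,
  C_*\epsilon\,\|\tilde u\|_{L^4}\|\tilde\omega\|_{L^{4/3}}
  \,\le\, C_*\epsilon\,\cD\,,
\end{equation}
by the Hardy-Littlewood-Sobolev inequality and \eqref{coerc}.

To estimate $Q[u_a]$ we fix $(s,\theta)$, and we compare its value at $y$ with
its value at $\rho$. Let
$\cR = \partial_t\omega_a + u_a\cdot\nabla\omega_a - \nu\Delta\omega_a$.
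Differentiating the identity $P(t,x,\omega_a) = 0$ once and twice, we find,
for $s = \omega_a(x)$,
\[
  \partial_tP = -P_s\,\partial_t\omega_a\,,\qquad
  \nabla P = -P_s\nabla\omega_a\,,\qquad
  \partial_s\frac{|\nabla P|^2}{P_s} - \Delta P = P_s\,\Delta\omega_a\,.
\]
Thus, if $\rho > 0$, we have $Q[u_a] = -\cR/|\partial_y\omega_a|$ at the point
$y = \rho$.

Next, $x\cdot u_a = \epsilon\,x\cdot u_g$, and we claim that
\begin{equation}\label{Qlip}
  \bigl|\partial_y\bigl(Q[u_a] - \epsilon\,x\cdot u_g\bigr)\bigr|
  \,\le\, C_*(\epsilon + \nu T)\,.
\end{equation}
Where $\varphi\zeta$ vanishes locally, this follows from \eqref{Qrad}.
Elsewhere $(y,s)$ stays in a compact set, and we have
\[
  \partial_tP + u_a\cdot\nabla P - x\cdot u_a \,=\, -\nu\bar\rho_\tau
  - \varphi\zeta_t - (x\cdot u_a)\varphi'\zeta
  - r^{-1}u_a^\theta\,\varphi\zeta_\theta\,,
\]
where $u_a^\theta$ is the azimuthal velocity. The radial derivative of $u_g$
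is bounded by $C_*$ on that set, because it can be expressed in terms of $g$,
$u_g$, and $u[\partial_\theta g]$. So the $y$-derivative of the right-hand
side is $\cO(\epsilon+\nu)$. By \eqref{zetaest}, the $y$-derivative of the
viscous term in \eqref{Qdef} is $\cO(\nu(1+\epsilon T^2))$, hence
$\cO(\nu T)$. This proves \eqref{Qlip}.

The function $x\cdot u_g$ vanishes at the origin. Setting
$L(t) = \|\nabla(x\cdot u_g)\|_{L^\infty}$, we see that its values at $y$ and
at $\max(\rho,0)$ differ by at most $L\sqrt{2|y-\rho|}$. Using \eqref{Qlip}
when $\rho > 0$ and \eqref{Qrad} when $\rho < 0$, we conclude that
\[
  |Q[u_a]| \,\le\, \one_{\{\rho>0\}}\,\frac{|\cR|}{|\partial_y\omega_a|}
  (\rho,\theta) + C_*(\epsilon+\nu T)|y-\rho| + \epsilon L\sqrt{2|y-\rho|}\,.
\]
We multiply by $|\sigma|$ and integrate. For the first term we use the
Cauchy-Schwarz inequality, \eqref{coerc}, and the change of variables
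$\D s = |\partial_y\omega_a|\dd\rho$. For the last one we use
$\iint|\sigma||y-\rho|^{1/2} \le \|\tilde\omega\|_{L^1}^{1/2}\cD^{1/2}$.
Together with \eqref{est1}, this gives
\[
  \iint\sigma\,Q[u]\dd s\dd x \,\le\, C\,\|\cR/\sqrt{q^\tau}\|_{L^2}\,\cD^{1/2}
  + C_*(\epsilon+\nu T)\,\cD + C\epsilon L\,\cD^{3/4}\,.
\]
We insert this bound in Lemma~\ref{lem:entropy} and take the supremum over
$[0,T]$. If $\kappa_*$ is small, the term that is linear in $\cD$ is absorbed,
and Young's inequality gives
\begin{equation}\label{Dfinal}
  \sup_{[0,T]}\cD^{1/2} \,\le\, C\cD(0)^{1/2}
  + C\int_0^T\|\cR/\sqrt{q^\tau}\|_{L^2}\dd t
  + C\Bigl(\epsilon\int_0^TL\dd t\Bigr)^2\,.
\end{equation}
It remains to observe that
\[
  \epsilon^{-1}\cR \,=\, \partial_tg + \Omega^\tau\partial_\theta g
  - q^\tau x\cdot u_g - \nu\Delta g + \epsilon\,u_g\cdot\nabla g\,.
\]
Outside $\cU$ only the third term is present. In $\cU$ we have
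$q^\tau \ge q/2$ and $|\Omega^\tau-\Omega| + |q^\tau-q| \le C_*\nu t$. The
proposition now follows from \eqref{Dfinal}, \eqref{Dinit}, and
\eqref{coerc}. \qed

\section{Relaxation of a planar vortex}\label{sec4}

We now prove Theorem~\ref{thm:2D}. Fix $f$ and $\eta \in (0,1)$, and let
$f^\lin(t) = e^{-t\Lambda}f$. It suffices to obtain \eqref{law} with $C\eta$
in place of $\eta$, where $C$ depends only on $W$. In this section $C_*$ may
depend on $f$ and $\eta$, but not on $\epsilon$, $\nu$, or $T$.

\subsection{Construction of the reference solution}

Choose $F \in \cT$ such that $\|F - f^+\|_X \le \eta$, and let $h$ be the
spiral \eqref{hdef}. By Proposition~\ref{prop:scat} and
Lemma~\ref{lem:spiral}, there exists $t_1 \ge 1$, independent of
$\nu \in [0,1]$, such that
\begin{equation}\label{t1def}
  \sup_{t\ge t_1}\|h(t) - D_\nu(t)f^\lin(t)\|_X \,\le\, 2\eta\,,\qquad
  \int_{t_1}^\infty\|q\,x\cdot u[h]\|_X\dd t \,\le\, \eta\,.
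\end{equation}
Next we truncate the Fourier series of $f$, with an error at most $\eta$ in
$X$. On the remaining modes $\Lambda$ is bounded, so the corresponding
solution is of class $C^1$ in time. We approximate it on $[0,t_1+1]$ by a
polynomial $g_1(t)$ with coefficients in $\cT$, in such a way that
\[
  \sup_{t\le t_1+1}\|g_1 - f^\lin\|_X \,\le\, 2\eta\,,\qquad
  \int_0^{t_1+1}\|\partial_tg_1 + \Lambda g_1\|_X\dd t \,\le\, \eta\,.
\]
Since $\|(1-D_\nu(t))g_1\|_X \le C_*\nu$ on that interval, we also have
$\|g_1 - D_\nu f^\lin\|_X \le 2\eta + C_*\nu$.

Let $\vartheta(t)$ be a smooth nondecreasing function equal to $0$ for
$t \le t_1$ and to $1$ for $t \ge t_1+1$. We define
$g = (1-\vartheta)g_1 + \vartheta h$. By construction and by \eqref{h1},
\begin{equation}\label{gprop}
  \|g(t) - D_\nu(t)f^\lin(t)\|_X \le 2\eta + C_*\nu\,,\qquad
  \int_0^T\|\partial_tg + \Lambda g - \nu\Delta g\|_X\dd t
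  \le 6\eta + C_*\nu T^2\,.
\end{equation}
Moreover $u_g$ satisfies the bounds on $x\cdot u$ in \eqref{h2}, with a
constant $C_*$. It follows that
\[
  |u_g\cdot\nabla g| \,\le\, |x\cdot u_g|\,|\partial_yg|
  + r^{-1}|u_g|\,|\partial_\theta g| \,\le\, C_*\,.
\]
Finally we choose the annulus $\cU$, containing the support of $g$, so large
that $m_\cU\int_0^\infty\|x\cdot u_g\|_{L^\infty}\dd t \le \eta$. Then $g$ is
admissible for all $T \ge 1$, with a fixed constant $M$.

\subsection{The mixing stage}

We apply Proposition~\ref{prop:stab}. Since $\log^2(1+T) \le CT$, the
estimates above give $\cN \le C\eta + C_*(\epsilon T + \nu T^2)$. So, if
$\epsilon T + \nu T^2$ is small enough,
\begin{equation}\label{stage1}
  \|\omega(t) - W^{\nu t} - \epsilon g(t)\|_{1,2} + \cD(t)^{1/2}
  \,\le\, C\eta\epsilon\,,\qquad 0 \le t \le T\,.
\end{equation}
The radial part of $D_\nu f^\lin$ is $f_0 = f_0^+$. Approximating $f_0$ by
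$F_0$, we see that
\begin{equation}\label{radial}
  \|e^{\nu t\Delta}f_0 - f_0\|_{1,2} \,\le\, C\eta + C_*\nu T\,.
\end{equation}
Part i) of the theorem follows from \eqref{gprop}, \eqref{stage1}, and
\eqref{radial}.

\subsection{Large times}

By \eqref{hdef} we have $|h(t) - F_0| \le C_*e^{-\nu t^3/C_*}$. We take
$T = K\nu^{-1/3}$, where $K \ge 1$ is so large that this quantity is at most
$\eta/C_*$ for $t \ge T$, for a constant $C_*$ that suffices in the bounds
below. We then choose $\kappa$ so small that the assumptions of part ii) imply
$T \ge t_1+1$, and that \eqref{stage1} holds. For $t \ge T$, the spiral term
in \eqref{law} is bounded by $C\eta\epsilon$ in view of \eqref{t1def}. So we
have to show that $\omega(t)$ remains close to
$e^{\nu t\Delta}(\bar\omega + \epsilon f_0)$. We use symmetrization, in the
spirit of \cite{GGL}.

The function $\Theta_1 = W^{\nu T} + \epsilon F_0$ is radial and satisfies
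$0 < -\Theta_1' \le C$. Its inverse $\rho_1(s)$ differs from $\rho(T,s,\theta)$
by at most $\eta\epsilon$, by the choice of $K$. Let $\cD_1[w]$ be the
quantity \eqref{Ddist} for the pair $(w,\Theta_1)$. The functions $\sigma$
associated with $\Theta_1$ and with $\omega_a(T)$ agree unless $y$ lies
between $\rho$ and $\rho_1$. Therefore
\[
  \cD_1[\omega(T)] \,\le\, \cD(T) + \eta\epsilon\|\tilde\omega(T)\|_{L^1}
  + C\eta^2\epsilon^2 \,\le\, C\eta^2\epsilon^2\,.
\]
Let $\omega^*$ be the symmetric decreasing rearrangement of $\omega(T)$. Up to
a constant, $\cD_1[w]$ is the sum of $\int yw\dd x$ and of a functional that
is invariant under rearrangements. Hence
\begin{equation}\label{Idef}
  \cI \,:=\, \int_{\R^2}y\bigl(\omega(T) - \omega^*\bigr)\dd x
  \,=\, \cD_1[\omega(T)] - \cD_1[\omega^*] \,\le\, C\eta^2\epsilon^2\,.
\end{equation}

For $t \ge T$ we set $\Theta = e^{\nu(t-T)\Delta}\omega^*$ and
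$\Theta_2 = e^{\nu(t-T)\Delta}\Theta_1$. The heat flow and the rearrangement
are contractions in $L^1$ and in $L^2$, so that
\begin{equation}\label{Thetaest}
  \|\Theta - \Theta_2\|_{1,2} + \|\Theta_2 - e^{\nu t\Delta}(\bar\omega
  + \epsilon f_0)\|_{1,2} \,\le\, C\eta\epsilon\,.
\end{equation}
The functions $\omega(t)$ and $\Theta(t)$ have the same integral, and their
second moments grow at the same rate. Thus $\int y(\omega-\Theta)\dd x = \cI$
for all $t \ge T$. We now invoke the comparison theorem for
convection-diffusion equations with a smooth, bounded, divergence-free drift
\cite[Section~4]{GGL}. It asserts that
\begin{equation}\label{talenti}
  \int\Phi(\omega)\dd x \le \int\Phi(\Theta)\dd x\,,\qquad
  \int_{|x|<R}\omega\dd x \le \int_{|x|<R}\Theta\dd x\,,
\end{equation}
for all $R > 0$ and all convex functions $\Phi \ge 0$ with $\Phi(0) = 0$.

Let $\rho_\Theta(s) = |\{\Theta > s\}|/(2\pi)$ and
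$\cC(s) = \int_0^s\rho_\Theta$. The function $\cC$ is a superposition, with
positive weights, of the functions $\min(s,\lambda) = s - (s-\lambda)_+$. So
\eqref{talenti} implies $\int\cC(\omega) \ge \int\cC(\Theta)$, and therefore
\[
  \int_{\R^2}\int_\Theta^\omega(y - \rho_\Theta)\dd s\dd x \,=\,
  \cI - \int_{\R^2}\bigl(\cC(\omega) - \cC(\Theta)\bigr)\dd x \,\le\, \cI\,.
\]
As in \eqref{coerc}, we deduce that $\|\omega-\Theta\|_{L^1} \le C\cI^{1/2}$.

By the proof of Lemma~\ref{lem:heat}, the function $Cy + \Theta_2$ is
nondecreasing in $y$ for a suitable $C$. The second inequality in
\eqref{talenti} thus gives $\int\Theta_2(\Theta-\omega)\dd x \le C\cI$. Since
$\|\omega\|_{L^2} \le \|\Theta\|_{L^2}$, we obtain
\[
  \|\omega-\Theta\|_{L^2}^2 \,\le\, 2\int_{\R^2}\Theta(\Theta-\omega)\dd x
  \,\le\, C\cI + 2\|\Theta-\Theta_2\|_{L^2}\|\omega-\Theta\|_{L^2}\,.
\]
In view of \eqref{Idef} and \eqref{Thetaest}, this proves part ii).

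Finally, the same function $g$ can be used for all data $\hat f$ that satisfy
the assumptions of the theorem and $\|\hat f - f\|_X \le \eta$. As
$\|\hat f - f\|_X^2 \le 2\|\hat f - f\|_{L^1}$, a finite covering gives the
uniformity on compact sets. \qed

\section{The energy spectrum of a stretched vortex}\label{sec5}

In this section constants may depend on $a$, $\chi$, $K$, $p$, and $W$. We
introduce the seminorm
\[
  [w]_k \,=\, \Bigl(\int_0^TS\,\bigl\|\chi(\sqrt S\,|D|/k)\,w(t)
  \bigr\|_{L^2}^2\dd t\Bigr)^{1/2} \,\le\, CT\sup_{t\le T}\|w(t)\|_{L^2}\,,
\]
so that $Z(k) = [\omega]_k^2$. The change of variables
$k' = \beta_na^{1/2}t^{3/2}$ shows that, for any $F \in X$,
\begin{equation}\label{ZFform}
  \epsilon^{-2}Z_F(k) \,=\, \sum_{n\neq0}\int_0^T\!\!\int_{\R^2}at\,
  \chi\Bigl(\frac{\beta_na^{1/2}t^{3/2}}{k}\Bigr)^2|F_n|^2\,
  e^{-2\nu\beta_n^2t^3/3}\dd x\dd t\,.
\end{equation}
Indeed, $at\dd t = \frac23a^{1/3}\beta_n^{-4/3}k'^{1/3}\dd k'$, and the
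condition $t < T$ reads $\beta_n > k'/k_T$. This is Lundgren's calculation
\cite{Lu,Gi}. In particular $Z_F(k)^{1/2}$ is a seminorm in $F$, which is
bounded by $C\epsilon T\|F\|_X$.

\subsection{The spectrum of a spiral}

\begin{lem}\label{lem:spec}
Let $F \in \cT$ satisfy $F_0 = 0$, and let $h$ be the spiral \eqref{hdef}. If
$0 \le \nu \le 1$, $t_0 \ge 0$, and $k^{2/3} \ge \max(1,t_0)$, then
\[
  \bigl|\,[h(\cdot+t_0)]_k^2 - \epsilon^{-2}Z_F(k)\bigr|
  \,\le\, C_F(1+t_0)\,k^{2/3}\,.
\]
\end{lem}

\begin{proof}
Radial multipliers preserve the Fourier modes in $\theta$, so we may consider
a single term of $h(t+t_0)$. It has the form $w = Ae^{-in\Omega(t+t_0)}$,
where $A$ is bounded in $C_c^\infty$, and $\beta_- \le \beta_n \le \beta_+$ on
its support for some $\beta_\pm > 0$. By nonstationary phase, for any $N$,
\begin{equation}\label{nonstat}
  |\hat w(\xi)| \,\le\, C_N(1 + t + |\xi|)^{-N}\qquad\hbox{unless}\quad
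  \frac{\beta_-}{2}(t+t_0) \le |\xi| \le 2\beta_+(t+t_0)\,.
\end{equation}
Let $t_k = k^{2/3}$ and $\mu = k/\sqrt S$, and let $c > 0$ be small. By
\eqref{nonstat}, the times $t \ge t_k/c$ contribute $\cO(1)$ to $[w]_k^2$, and
they do not contribute to \eqref{ZFform}. If $1+t_0 \ge ct_k$, both terms in
the statement are therefore $\cO(t_k^2)$, and we are done. Otherwise, the
times $t \le ct_k$ are negligible too, for the same reason.

In the remaining interval, both $t$ and $\mu$ are comparable to $t_k$. Let
$\check\chi$ be the inverse Fourier transform of $\chi(|\xi|)$, so that
$\chi(|D|/\mu)w(x) = \int\check\chi(z)\,w(x-z/\mu)\dd z$. By Taylor's formula,
\[
  \bigl\|w(\cdot-z/\mu) - e^{in(t+t_0)\nabla\Omega\cdot z/\mu}\,w\bigr\|_{L^2}
  \,\le\, C\Bigl(\frac{|z|}{\mu} + \frac{t|z|^2}{\mu^2}\Bigr)\,.
\]
Hence $\chi(|D|/\mu)w = \chi(\beta_n(t+t_0)/\mu)\,w + \cO(t_k^{-1})$ in $L^2$,
and this error contributes $\cO(t_k)$ to $[w]_k^2$. To arrive at
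\eqref{ZFform}, it remains to replace $t+t_0$ by $t$ and $S$ by $at$. This
changes the time integrand by $\cO(1+t_0)$, on an interval of length
$\cO(t_k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

In both parts we have $k \ge cT^{3/4}$, so the multiplier in $[\,\cdot\,]_k$
is supported in the region $|\xi| \ge cT^{1/4}$. As $\bar\omega \in H^N$ for
all $N$ and $\epsilon \ge T^{-p}$, the vortex core is negligible:
\begin{equation}\label{core}
  [W^{\nu t}]_k \,\le\, C\epsilon\,.
\end{equation}
We also note that $\nu T^2 \le K/T$.

\smallskip\noindent{\bf Part a).} The first claim is Lemma~\ref{lem:Afinite}.
Fix $\eta > 0$, and take $F$, $h$, $t_1$ as in Section~\ref{sec4}. If $T$ is
large and $\epsilon T$ is small, Theorem~\ref{thm:2D}~i) and \eqref{t1def}
give
\[
  \omega \,=\, W^{\nu t} + \epsilon\,e^{\nu t\Delta}f_0
  + \epsilon(h - F_0) + \epsilon\,e\,,
\]
where $\|e(t)\|_{L^2} \le C\eta$ for $t_1 \le t \le T$, and
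$\|e(t)\|_{L^2} \le C$ for $t \le t_1$. Thus $[e]_k \le C\eta T + Ct_1$. Here
$k$ is comparable to $T^{3/2}$, so the multiplier is supported in
$|\xi| \ge cT$. Since $f_0 \in L^2$, it follows that
$[e^{\nu t\Delta}f_0]_k = o(T)$. By Lemma~\ref{lem:spec} with $t_0 = 0$, we
have $\epsilon[h-F_0]_k = Z_F(k)^{1/2} + o(\epsilon T)$. Finally,
$|Z_F^{1/2} - Z_{f^+}^{1/2}| \le C\eta\epsilon T$. Altogether,
\[
  \bigl|Z(k)^{1/2} - Z_{f^+}(k)^{1/2}\bigr| \,\le\,
  \bigl(C\eta + o(1)\bigr)\epsilon T\,.
\]
As $\eta$ is arbitrary and $k^{2/3}$ is comparable to $T$, this proves
\eqref{mainA}.

\smallskip\noindent{\bf Part b).} Let $t_0 = T^{1/2}$. We apply
Proposition~\ref{prop:stab} with $g(t) = h(t+t_0)$ and $f = g(0)$, for a fixed
annulus containing the support of $F$. Since $F_0 = 0$,
Lemma~\ref{lem:spiral} gives $|u_g\cdot\nabla g| \le C/(t+t_0)$. Using the
other bounds in that lemma, we find
\[
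  \cN \,\le\, C\bigl(t_0^{-1} + \nu T^2 + \epsilon\log^2T\bigr)
  \,\le\, CT^{-1/2}\,.
\]
Together with \eqref{core}, this implies
$[\omega - \epsilon g]_k \le C\epsilon T^{1/2}$. If $k \ge T^{3/4}$,
Lemma~\ref{lem:spec} shows that
\[
  [g]_k^2 \,=\, \epsilon^{-2}Z_F(k) + \cO(T^{1/2}k^{2/3})\,,
\]
and in particular $[g]_k \le Ck^{2/3}$. Therefore
$|Z(k) - Z_F(k)| \le C\epsilon^2(T^{1/2}k^{2/3} + T)$, which gives
\eqref{mainB}. \qed

\section{Realization by periodic solutions}\label{sec6}

The ABC flow
\[
  \mathbf U(\mathbf x) \,=\, \frac{a}{\sqrt2}\bigl(\sin x_3 + \cos x_2\,,\
  \sin x_1 + \cos x_3\,,\ \sin x_2 + \cos x_1\bigr)
\]
satisfies $\curl\mathbf U = \mathbf U$. So $e^{-\nu_*t'}\mathbf U$ solves the
Navier-Stokes equations with viscosity $\nu_*$. At the point
$\mathbf x_* = -\frac\pi4(1,1,1)$ the field $\mathbf U$ vanishes, and its
gradient is a symmetric matrix with eigenvalues $-a/2,-a/2,a$. After a
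rotation of the axes, this gradient is the strain
$\mathbf A = \mathrm{diag}(-a/2,-a/2,a)$ that appears in \eqref{lund}. We
insert at $\mathbf x_*$ a tube of radius $\ell$ and length $\ell/\delta$. The
use of a slow variable along the axis is classical, see for instance
\cite{CG}.

\begin{prop}\label{prop:embed}
Let $\nu, T, \eta > 0$, let $J \subset (0,\infty)$ be compact, and let
$\omega$ be a solution of \eqref{omeq} with initial data in
$L^1\cap L^\infty$. There exist $\ell,\delta > 0$ and a smooth solution
$\mathbf u$ of the unforced Navier-Stokes equations on $\T^3\times[0,t_*]$,
with viscosity $\nu\ell^2$, such that
\[
  \bigl|\delta\ell^{-3}Z_{\mathbf u}(k/\ell) - Z(k)\bigr| \,\le\, \eta
  \qquad\hbox{for all } k \in J\,.
\]
\end{prop}

\begin{proof}
{\bf Step 1.} If $\hat\omega$ is another solution of \eqref{omeq}, then
\[
  \frac{\D}{\D t}\|\hat\omega-\omega\|_{L^{4/3}} \,\le\,
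  \|u[\hat\omega-\omega]\|_{L^4}\|\nabla\omega\|_{L^2} \,\le\,
  C\|\nabla\omega\|_{L^2}\|\hat\omega-\omega\|_{L^{4/3}}\,,
\]
and $\|\nabla\omega\|_{L^2}$ is integrable over $[0,T]$ because $\nu > 0$. We
can approximate $\omega(0)$ in $L^{4/3}$ by uniformly bounded functions in
$C_c^\infty$ with zero mean. The solutions then converge in $C^0([0,T],L^2)$.
So we may assume that $\omega(0)$ is such a function, in which case
$u(0) \in H^N$ for all $N$.

Take $\psi \in C_c^\infty((0,1))$ such that $0 \le \psi \le 1$. Let
$u(x,t;z)$ and $\pi(x,t;z)$ be the velocity and the pressure of the planar
solution with initial velocity $\psi(z)u(0)$. They are smooth functions of
$(t,z)$ with values in $H^N(\R^2)$ for all $N$, and they vanish for
$z \notin (0,1)$. The enstrophy of each slice is at most that of $\omega(0)$.
So, if $\psi = 1$ outside a subset of $(0,1)$ of small measure,
\begin{equation}\label{slices}
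  \Bigl|\int_0^1[\omega(\cdot\,;z)]_k^2\dd z - Z(k)\Bigr| \,\le\, \frac\eta2
  \qquad\hbox{for all } k > 0\,.
\end{equation}

\noindent{\bf Step 2.} Given $\delta > 0$, we approximate $u$ and $\pi$ within
$\delta$ in $C^6([0,T]\times\R,H^8(\R^2))$ by smooth functions $u^\delta$ and
$\pi^\delta$. We require that they have compact support in $x$, that they
vanish for $z \notin (0,1)$, and that $u^\delta$ is divergence-free. This is
achieved by projecting onto finite-dimensional spaces of test functions. For
$\mathbf X = (x,x_3) \in \R^3$ we define
\[
  \mathbf V \,=\, \bigl(\sqrt S\,u^\delta(\sqrt Sx,t;\delta x_3/S)\,,\ 0\bigr)\,,
  \qquad \Pi \,=\, S\,\pi^\delta(\sqrt Sx,t;\delta x_3/S)\,.
\]
The field $\mathbf V$ is divergence-free and bounded in $W^{4,\infty}$,
uniformly in $\delta$. The horizontal part of
\begin{equation}\label{res3D}
  \partial_{t'}\mathbf V + (\mathbf A\mathbf X + \mathbf V)\cdot\nabla\mathbf V
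  + \mathbf A\mathbf V + \nabla\Pi - \nu\Delta\mathbf V
\end{equation}
is equal to $S^{3/2}(\partial_tu^\delta + u^\delta\cdot\nabla u^\delta
+ \nabla\pi^\delta - \nu\Delta u^\delta) - \nu\partial_3^2\mathbf V$, and the
vertical part is $\partial_3\Pi$. These terms are $\cO(\delta)$ on each slice,
and the tube has length $\cO(\delta^{-1})$. So \eqref{res3D} is
$\cO(\delta^{1/2})$ in $H^3(\R^3)$, uniformly on $[0,t_*]$.

\smallskip\noindent{\bf Step 3.} In the rotated axes, the field
$\mathbf U_\ell = \ell^{-1}e^{-\nu\ell^2t'}\mathbf U(\mathbf x_* + \ell\mathbf X)$
solves the Navier-Stokes equations with viscosity $\nu$ on the torus dilated
by the factor $\ell^{-1}$. Its gradient is bounded in $W^{3,\infty}$, and it
converges to $\mathbf A\mathbf X$ in $C^\infty_{\rm loc}$ as $\ell\to0$. Since
$\mathbf V$ and $\Pi$ have compact support, $\mathbf U_\ell + \mathbf V$ is an
approximate solution on the dilated torus, with a residual that is
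$\cO(\delta^{1/2})$ in $H^3$ if $\ell \le \ell(\delta)$.

Let $\mathbf U_\ell + \mathbf V + \mathbf w$ be the exact solution with
$\mathbf w(0) = 0$. The standard energy estimate involves only the gradient of
the approximate solution, and gives
\[
  \frac{\D}{\D t'}\|\mathbf w\|_{H^3} \,\le\, C\bigl(\|\mathbf w\|_{H^3}
  + \|\mathbf w\|_{H^3}^2 + \delta^{1/2}\bigr)\,,
\]
where $C$ is independent of $\ell$ and $\delta$. If $\delta$ is small, the
solution thus exists on $[0,t_*]$ and satisfies
$\|\mathbf w\|_{H^3} \le C\delta^{1/2}$. We define $\mathbf u$ by scaling back
to $\T^3$, which does not change the values of the vorticity.

\smallskip\noindent{\bf Step 4.} For $k \in J$ and small $\ell$, the
multiplier $\chi(|D|/k)$ annihilates $\mathbf U_\ell$. As $\ell\to0$, the
squared norm of $\chi(|D|/k)\curl\mathbf V$ on the dilated torus is a Riemann
sum that converges to the squared norm on $\R^3$. The contributions of
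$\mathbf w$ and of the horizontal part of $\curl\mathbf V$ are
$\cO(\delta^{1/2})$ in $L^2$. In the variable $z = \delta x_3/S$, the symbol
of $|D|$ is $(|\xi|^2 + \delta^2S^{-2}\xi_z^2)^{1/2}$, and
$\D x_3 = S\delta^{-1}\D z$. Letting first $\ell\to0$ and then $\delta\to0$,
we conclude by dominated convergence that
\[
  \delta\ell^{-3}Z_{\mathbf u}(k/\ell) \,\longrightarrow\,
  \int_0^1\!\!\int_0^{t_*}S^2\,\bigl\|\chi(\sqrt S\,|D|/k)\,\omega(t;z)
  \bigr\|_{L^2}^2\dd t'\dd z \,=\, \int_0^1[\omega(\cdot\,;z)]_k^2\dd z\,,
\]
uniformly for $k \in J$. The result follows from \eqref{slices}.
\end{proof}

\noindent{\bf End of the proof of Theorem~\ref{thm:torus}.} Let $W$ and $F$ be
as in Theorem~\ref{thm:main}~b). There exists $\lambda_0 \in (0,1)$ such that
$\cA_F(\lambda) = \cA_F(0) > 0$ for $\lambda \le \lambda_0$. We fix
$K = (2N/\lambda_0)^2$, and we take $\nu = KT^{-3}$ and $\epsilon = \kappa/T$.
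Then $k_T = K^{1/2}(a/\nu)^{1/2}$. If $k$ belongs to
$J = (a/\nu)^{1/2}[N^{-1},N]$, the factor $\cA_F(k'/k_T)$ is constant on the
shell $k/2 \le k' \le 2k$, and $Z_F(k)$ is comparable to $\epsilon^2k^{4/3}$.
By \eqref{mainB}, we thus have $Z(k)/Z_F(k) = 1 + \cO(T^{-1/2})$ uniformly on
$J$. We fix $T$ large and apply Proposition~\ref{prop:embed}, with an error
much smaller than the minimum of $Z_F$ over $J$. Since $\nu_* = \nu\ell^2$, we
have $k_d = \ell^{-1}(a/\nu)^{1/2}$, and the theorem follows. \qed

\end{document}
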